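\documentclass[10pt,leqno,a4paper]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Lb}{\underline L}
\newcommand{\del}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title{Large solutions of the massive Maxwell-Klein-Gordon system in two spatial dimensions: Neutralization in a strong coupling case}
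\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the massive Maxwell-Klein-Gordon system in $\RR^{2+1}$, a strongly coupled wave-Klein-Gordon system, for smooth localized data of finite energy and arbitrary size. We prove that every solution neutralizes: the charge carried by each range of velocities tends to zero. The Maxwell field decays in the mean faster than the critical rate $t^{-1}$, and its energy leaves the interior of the light cone in logarithmic mean. As a consequence, even with arbitrary phase corrections, a pair of amplitudes occurs as a scattering profile if and only if the two amplitudes have the same modulus.
\end{abstract}

\section{Introduction}
\subsection{The problem}
This article concerns the long-time effect of strong coupling in two-dimensional wave-Klein-Gordon systems. Following Ma \cite{Ma}, the coupling is called strong when the wave equation has a quadratic source made of Klein-Gordon components only. We consider the basic physical example, scalar electrodynamics:
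\begin{equation}\label{MKG}
D^\mu D_\mu\phi=\phi,\qquad \del_\mu F^{\mu\nu}=J^\nu:=\im(\bar\phi D^\nu\phi)\qquad\text{in }\RR^{2+1}.
\end{equation}
Here $\phi$ is complex valued, $D_\mu=\del_\mu+iA_\mu$, $F=dA$, the metric is $g=\mathrm{diag}(-1,1,1)$ and $\Box=\del^\mu\del_\mu$. In the Lorenz gauge \eqref{MKG} reads
$$
\Box A_\nu=\im(\bar\phi\del_\nu\phi)+A_\nu|\phi|^2,\qquad \Box\phi-\phi=-2iA^\mu\del_\mu\phi+A^\mu A_\mu\phi .
$$
With $|F|^2=F_{01}^2+F_{02}^2+F_{12}^2$, the conserved energy is
$$
\Ecal=\int_{\RR^2}\Tcal_{00}\,dx,\qquad \Tcal_{00}=\tfrac12\big(|F|^2+|D_t\phi|^2+|D_x\phi|^2+|\phi|^2\big).
$$
Smooth data satisfying the Gauss constraint generate global smooth solutions, by Moncrief \cite{Mon} and Ginibre-Velo \cite{GV}. To our knowledge the asymptotic behavior of the finite energy solutions has remained unknown, even for small data.

In \cite{Ma}, small solutions of a strongly coupled model are shown to be global, with the decay $t^{-1}$ for the massive component and, away from the light cone, for the gradient of the wave component. For related two-dimensional results see \cite{Dong}, \cite{DuM}, \cite{DW}, \cite{DMY}, \cite{IS}, \cite{DLMY}, and \cite{LY} for a Hartree model. These works are perturbative, and the massive field stays close to a linear one up to a phase. Decay of large Chern-Simons-Higgs fields is studied in \cite{WY}, and planar electrostatic plasmas in \cite{DR}, \cite{BMP}. In $\RR^{3+1}$, small solutions of \eqref{MKG} decay and scatter after a logarithmic phase correction, and solutions can be built from scattering data, see \cite{KWY}, \cite{Chen}. See also \cite{HIS} for the Maxwell-Dirac system. We will show that this picture fails in $\RR^{2+1}$.

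\subsection{Phase correction v.s. amplitude correction}
Let $\DD$ be the unit disc, and let $a=(a_+,a_-)\in L^2(\DD)^2$ be extended by zero. We put
\begin{equation}\label{da}
d_a(t):=\inf_{\vartheta_+,\vartheta_-}\bigg\|\binom{\phi}{D_t\phi}(t,x)-\frac1t\sum_\pm e^{i\vartheta_\pm(x)}a_\pm(x/t)\binom{\sqrt{1-|x/t|^2}}{\pm i}\bigg\|_{L^2_x},
\end{equation}
where $\vartheta_\pm$ range over all real measurable functions. We call $a$ a {\sl profile} of the solution if $d_a(t)\to0$ as $t\to\infty$. This notion is gauge invariant, and it covers modified scattering with any phase correction. By stationary phase and density, the free solution $\sum_\pm e^{\pm it\langle\nabla\rangle}f_\pm$ with $f_\pm\in H^1$ (and $A=0$) has the profile
\begin{equation}\label{free}
a_\pm(y)=\gamma^3|\hat f_\pm(\mp\gamma y)|,\qquad \gamma=(1-|y|^2)^{-1/2},
\end{equation}
the Fourier transform being unitary. So for the free equation $|a_+|$ and $|a_-|$ are independent.

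If $|a_+|\ne|a_-|$, the charge density in $d$ space dimensions has size $t^{-d}$ inside the light cone, and it creates a force of size $t^{1-d}$. For $d=3$ this force is integrable in time, and only the phase is corrected. For $d=2$ it has exactly the critical decay identified in \cite{Ma}. It then changes the velocities, hence the amplitudes. Heuristically, data of size $\vep$ leave the linear regime when $\log t\simeq\vep^{-2}$. For this reason we use no perturbative argument, and smallness plays no role.

\subsection{Magnetic energy v.s. electric energy}
Consider the observers moving along the rays $x=yt$. The multiplier $\del_s$, where $s=\sqrt{t^2-|x|^2}$, gives an integrated decay estimate for the magnetic and kinetic energy that they measure. Estimates of this kind are familiar for the Klein-Gordon equation \cite{Nak} and for wave maps \cite{ST}. In two dimensions the electric stress is trace-free, so the electric energy is absent from this estimate.

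On the other hand, a trace-free stress is a quadratic differential on the hyperboloids, and momentum conservation makes it holomorphic in the limit $s\to\infty$. This is the Hopf differential argument from harmonic maps, which was applied to limits of vortex distributions in \cite{SS}. Finite energy forces the limit to vanish. We learn in this way that the complex {\sl square} of the rescaled electric field tends weakly to zero.

The main work is to pass from the square to the field. Large solutions come with no uniform bound beyond the energy, and \eqref{MKG} has no conserved number of particles. There are three obstacles.

- The field could rotate rapidly in time. We exclude this by a frequency estimate based on the finite speed of propagation.

- Concentrations could cancel the square of the weak limit. Here we use the concentration-cancellation idea of DiPerna-Majda \cite{DM} and Delort \cite{Del}, in the symmetrized form of \cite{Sch}.

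- Energy could remain in the Coulomb fields of many small charged lumps. These fields are isotropic, so no fixed test function detects them. We construct a multiplier from the solution itself which follows all the lumps at once.

\subsection{Main results and structure of the article}
\begin{theorem}\label{thm1}
Let $(A,\phi)$ be a smooth solution of \eqref{MKG} such that
\begin{equation}\label{loc}
\int_{\RR^2}(1+|x|)\,\Tcal_{00}(0,x)\,dx<\infty .
\end{equation}
Then the following limits hold as $T\to\infty$.

{\rm (a)} For every bounded continuous function $\chi$ on $\RR^2$,
$$
\int_{\RR^2}J^0(T,x)\,\chi(x/T)\,dx\to0 .
$$

{\rm (b)} For every $1\le p<2$,
$$
\frac1{T^3}\int_T^{2T}\!\!\int_{|x|\le t}|tF|^p\,dxdt\to0,\qquad \frac1T\int_T^{2T}\|\phi(t)\|_{L^4(\RR^2)}^4\,dt\to0 .
$$

{\rm (c)} For every $c<1$,
$$
\frac1{\log T}\int_1^T\!\!\int_{|x|\le ct}|F|^2\,dx\,\frac{dt}t\to0 .
$$
If \eqref{loc} is replaced by $\Ecal<\infty$, then {\rm(a)} and {\rm(b)} hold as $T\to\infty$ outside a set of logarithmic density zero.
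\end{theorem}

\begin{theorem}\label{thm2}
{\rm (a)} A pair $a\in L^2(\DD)^2$ is a profile of some smooth finite energy solution of \eqref{MKG} if and only if $|a_+|=|a_-|$ almost everywhere.

{\rm (b)} Let $\phi_0\in C_c^\infty(\RR^2)$ be such that $|\hat\phi_0|$ is not even, and let $\psi=\cos(t\langle\nabla\rangle)\phi_0$. There is $c_0>0$ such that for every $\vep>0$, the solution with data $(\phi,D_t\phi,A,F)=(\vep\phi_0,0,0,0)$ satisfies
$$
\liminf_{t\to\infty}\ \inf_{\vartheta}\big\|(\phi,D_t\phi)(t)-\vep e^{i\vartheta(x)}(\psi,\del_t\psi)(t)\big\|_{L^2(\RR^2)}\ge c_0\vep .
$$
\end{theorem}

Thus for arbitrarily small compactly supported data, the nonlinear correction becomes as large as the solution, in every gauge.

\begin{remark}
In two dimensions finite energy forces the total charge to vanish. The content of Theorem \ref{thm1}(a) is that the charge eventually vanishes at each velocity separately. Solutions with nonzero total charge are not treated here. We obtain no rate, and we do not claim that every solution has a profile. The restriction $c<1$ in (c) is necessary because of free radiation. We do not know whether the time average in (c) can be removed.
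\end{remark}

The article has two parts. Sections \ref{sec-basic} to \ref{sec-cauchy} contain the tools: the equations on hyperboloids, the integrated decay estimate, the frequency estimate and three lemmas on Cauchy transforms. Sections \ref{sec-weak} to \ref{sec-profile} contain the proofs of the theorems. The differential identities are checked in the Appendix.

\section{Basic facts in the hyperboloidal foliation}\label{sec-basic}
Throughout, $(A,\phi)$ is a smooth solution with $\Ecal<\infty$. Constants may depend on $\Ecal$ unless they are called universal.

\subsection{The energy-momentum tensor}
The tensor
$$
\Tcal_{\mu\nu}=F_{\mu\alpha}F_\nu{}^\alpha+\re(\overline{D_\mu\phi}D_\nu\phi)-g_{\mu\nu}\big(\tfrac14F_{\alpha\beta}F^{\alpha\beta}+\tfrac12\overline{D^\alpha\phi}D_\alpha\phi+\tfrac12|\phi|^2\big)
$$
is divergence free and satisfies the dominant energy condition. Also $|J^\nu|\le\Tcal_{00}$. Let $r=|x|$, $L=\del_t+\del_r$, $\Lb=\del_t-\del_r$, and let the index $\theta$ refer to the unit angular vector. Then
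$$
\Tcal_{LL}=F_{L\theta}^2+|D_L\phi|^2,\quad \Tcal_{\Lb\Lb}=F_{\Lb\theta}^2+|D_{\Lb}\phi|^2,\quad \Tcal_{L\Lb}=F_{tr}^2+|D_\theta\phi|^2+|\phi|^2,
$$
$$
2\Tcal_{\theta\theta}=F_{tr}^2+|D_\theta\phi|^2-|\phi|^2-F_{L\theta}F_{\Lb\theta}+\re(\overline{D_L\phi}D_{\Lb}\phi),
$$
so that
\begin{equation}\label{angular}
2|\Tcal_{\theta\theta}|\le\Tcal_{L\Lb}+(\Tcal_{LL}\Tcal_{\Lb\Lb})^{1/2}.
\end{equation}
The multiplier $\del_t$ gives, in $t\geq0$ and for $r_0\ge0$,
\begin{equation}\label{flux}
\int_{r\ge t+r_0}\Tcal_{00}(t,x)\,dx\le\int_{r\ge r_0}\Tcal_{00}(0,x)\,dx,\qquad \int_{\{t-r=\mathrm{const}\}}\Tcal(\del_t,L)\,dx\le\Ecal .
\end{equation}
For a unit timelike vector $N$ and an orthonormal basis $E_1,E_2$ of $N^\perp$, we write
$$
\varkappa_N:=F(E_1,E_2)^2+|D_{E_1}\phi|^2+|D_{E_2}\phi|^2 .
$$

\subsection{The equations on the Poincar\'e disc}
We parametrize $\{r<t\}$ by $\tau=\log s$ and $z\in\DD$:
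$$
t=s(\Omega-1),\qquad x=s\Omega z,\qquad \Omega=\frac2{1-|z|^2},\qquad R:=s\Omega .
$$
Then $g=-ds^2+R^2|dz|^2$ and $dtdx=sR^2\,d\tau dz$. The level sets of $s$ are the hyperboloids $\Hcal_s$. The indices $a,b$ and the operators $\nabla$, $\dv$, $\curl$, $\nabla^\perp=(-\del_2,\del_1)$ now refer to the Euclidean variable $z$. We introduce
$$
\aligned
&e_a=F(\del_s,\del_a),\quad b=R^{-1}F(\del_1,\del_2),\quad \rho=-R^2\im(\bar\phi D_s\phi),\quad j_a=s\im(\bar\phi D_a\phi),\\
&\kappa=b^2+\sum_a|D_a\phi|^2=R^2\varkappa_{\del_s},\qquad n=\tfrac12\big(|e|^2+\kappa+R^2|D_s\phi+s^{-1}\phi|^2+R^2|\phi|^2\big),\\
&P_a=-s\Omega^2\Tcal(\del_s,\del_a),\qquad w=\tfrac14\nabla|\phi|^2,\qquad q=\Omega^{-2}P-2w,\\
&\Sigma_{ab}=\tfrac12|e|^2\delta_{ab}-e_ae_b,\qquad \Pi_{ab}=\tfrac12b^2\delta_{ab}+\re(\overline{D_a\phi}D_b\phi).
\endaligned
$$

\begin{lemma}\label{lem-id}
The following identities hold:
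\begin{gather}
\dv e=\rho,\qquad \curl e=\Omega(\del_\tau+1)b,\qquad \del_\tau e=\nabla^\perp(b/\Omega)-j,\label{maxwell}\\
\del_\tau\rho+\dv j=0,\qquad \del_\tau n+\dv q=-\kappa,\label{mass}\\
(\del_\tau+1)(P+\Omega^2\del_\tau w)+\dv(\Sigma+\Pi)=\kappa\nabla\log\Omega+\Omega^2\nabla(\Omega^{-2}\dv w).\label{momentum}
\end{gather}
\end{lemma}
The proof is in the Appendix. For a vector $u$ we write $\mathbf u=u_1-iu_2$, and we put $H:=\mathbf e^2$. A test vector field $Y$ is identified with $Y_1+iY_2$. With $\bar\del=\frac12(\del_1+i\del_2)$, one has
\begin{equation}\label{hopf}
\Sigma:\nabla Y=-\re(H\bar\del Y).
\end{equation}

\subsection{Bounds from the standard energy}
In what follows $\tau\ge0$, the letter $Z$ denotes a compact subset of $\DD$, and
$$
K_Z(\tau):=\int_Z\kappa(\tau,z)\,dz .
$$
Directly from the definitions, on $Z$,
\begin{equation}\label{pointwise}
|\rho|\le n,\qquad |\Pi|\le\kappa\le2n,\qquad |j|+|P|+|q|+s|w|\le C_Z\sqrt{n\kappa}.
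\end{equation}
Let $n_0=R^2\Tcal(\del_t,\del_s)$ be the standard energy density on $\Hcal_s$. It is comparable to $n$ on $Z$, and the energy identity gives
\begin{equation}\label{energy}
\int_\DD n_0\,dz\le\Ecal,\qquad \int_Zn\,dz\le C_Z .
\end{equation}
Causal curves satisfy $|dz/d\tau|\le\Omega^{-1}<1$. So if the closed $d$-neighborhood $Z_d$ of $Z$ lies in $\DD$, the local energy inequality gives
\begin{equation}\label{speed}
\int_Zn_0(\tau',z)\,dz\le\int_{Z_d}n_0(\tau,z)\,dz\qquad\text{for }|\tau-\tau'|\le d .
\end{equation}
Since $-g(\del_t,\del_s)=\Omega-1\ge\Omega/2$, the Maxwell part of $n_0$ is at least $\frac14\Omega(|e|-|b|)^2$. Hence
\begin{equation}\label{weight}
\Omega|e|^2\le8n_0+2\Omega\kappa .
\end{equation}
Finally let $\zeta$ be a smooth function supported in $Z$. We combine $\|f\|_4^4\le C\|f\|_2^2\|\nabla f\|_2^2$ with $|\nabla|\phi||^2\le\kappa$ and \eqref{energy} to get
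\begin{equation}\label{L4}
\int|\zeta\phi|^4\,dz\le C_\zeta s^{-2}\big(K_Z(\tau)+s^{-2}\big).
\end{equation}

\section{Decay bounds based on the normal multiplier}\label{sec-mor}
\subsection{The estimate}
Let $\Kcal=\{t-r\ge1\}$ and $K(\tau)=\int_{\Hcal_s\cap\Kcal}\kappa\,dz$. For each $Z$ we have $K_Z(\tau)\le K(\tau)$ when $\tau$ is large.

\begin{proposition}\label{prop-mor}
{\rm(i)} If \eqref{loc} holds, then $\int_1^\infty K(\tau)\,d\tau<\infty$.

{\rm(ii)} If $\Ecal<\infty$, then $\tau^{-1}\int_0^\tau K_Z\to0$ as $\tau\to\infty$, for every $Z$.
\end{proposition}

Both parts use $N=\del_s$ and the current
$$
\Pcal_\mu=\Tcal_{\mu\nu}N^\nu+\tfrac12s^{-1}\del_\mu|\phi|^2-\tfrac12|\phi|^2\del_\mu(s^{-1}).
$$
We have $\del_\mu N_\nu=s^{-1}(g_{\mu\nu}+N_\mu N_\nu)$ and $\Box(s^{-1})=0$. By \eqref{stress}, the trace of $\Tcal$ on $N^\perp$ is $\varkappa_N-\frac12\Box|\phi|^2$. Therefore
\begin{equation}\label{current}
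\del^\mu\Pcal_\mu=s^{-1}\varkappa_N,\qquad R^2\Pcal(N)=n\ge0,\qquad s^{-1}\varkappa_N\,dtdx=\kappa\,d\tau dz .
\end{equation}

\subsection{Proof for localized data}
We first bound a weighted flux through $\del\Kcal$. In the region $\{t\ge2,\ r\ge t-1\}$ put
$$
v=t+r,\quad \ell=r-t+2,\quad \lambda=(v/\ell)^{1/2},\qquad X=(v\ell)^{1/2}L+5\big(\ell+\ell^{3/2}v^{-1/2}\big)\del_t .
$$
Here $1\le\ell\le v\le3r$, and the space-time gradients of $\ell$ and $v$ are $L$ and $-\Lb$. So by \eqref{angular},
$$
\aligned
\del^\mu(\Tcal_{\mu\nu}X^\nu)&=\frac\lambda2\Tcal_{LL}-\frac1{2\lambda}\Tcal_{L\Lb}+\frac{(v\ell)^{1/2}}r\Tcal_{\theta\theta}+5\Big(1+\frac3{2\lambda}\Big)\Tcal(L,\del_t)+\frac5{2\lambda^3}\Tcal(\Lb,\del_t)\\
&\ge\frac\lambda2\Tcal_{LL}+\frac12\Tcal_{L\Lb}+\frac5{4\lambda^3}\Tcal_{\Lb\Lb}-\frac3{2\lambda}(\Tcal_{LL}\Tcal_{\Lb\Lb})^{1/2}\ge0 .
\endaligned
$$
We integrate over the part $v\le v_1$ of the region and let $v_1\to\infty$. Since $X$ is future causal, the flux through $\{v=v_1\}$ has the good sign. We obtain
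\begin{equation}\label{wflux}
\int_{\del\Kcal\cap\{t\ge2\}}\big(v^{1/2}\Tcal_{LL}+\Tcal(\del_t,L)\big)dx\le C\int(1+r)\Tcal_{00}(2,x)\,dx,
\end{equation}
which is finite by \eqref{loc} and \eqref{flux}.

On $\del\Kcal$ one has $s^2=v$ and $2N=v^{1/2}L+v^{-1/2}\Lb$. Thus
$$
\Pcal(L)=\tfrac12v^{1/2}\Tcal_{LL}+\tfrac12v^{-1/2}\Tcal_{L\Lb}+v^{-1/2}\re(\bar\phi D_L\phi)+\tfrac12v^{-3/2}|\phi|^2,
$$
and this is integrable by \eqref{wflux}. We integrate \eqref{current} over $\Kcal\cap\{2\le s\le s_1\}$. The set $\Hcal_2\cap\Kcal$ is compact, and the term on $\Hcal_{s_1}$ has the good sign. This proves (i).

\subsection{Proof for finite energy data}
We shift the vertex, as in \cite{ST}. Fix $\Lambda>1$, and let $s_T,N_T,\Pcal^T$ be the above objects with vertex $(-T,0)$, where $T\ge1$. We integrate \eqref{current} over $\{r\le t,\ T\le t\le\Lambda T\}$.

In this region $|\Pcal^T(\del_t)-\Tcal(N_T,\del_t)|\le C\Tcal_{00}$. On the bottom $N_T$ is uniformly bounded, and on the top $\Tcal(N_T,\del_t)\ge0$. On the lateral boundary $|\Pcal^T(L)|\le C_\Lambda\Tcal(\del_t,L)$, whose integral tends to zero as $T\to\infty$ by \eqref{flux}. Hence
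$$
\limsup_{T\to\infty}\int_T^{\Lambda T}\!\!\int_{r\le t}s_T^{-1}\varkappa_{N_T}\,dxdt\le C
$$
with $C$ independent of $\Lambda$. For $r\le ct$, $c<1$, we have $s_T\le2t$ and $|N-N_T|\le C_cT/t$. So there $\varkappa_N\le2\varkappa_{N_T}+C_c(T/t)^2\Tcal_{00}$. It follows that $\limsup_{\tau\to\infty}\int_\tau^{\tau+l}K_Z\le C_Z$ for every $l>0$, with $C_Z$ independent of $l$. This proves (ii). \qed

\subsection{Quiet sequences}\label{subsec-quiet}
A sequence $\tau_k\to\infty$ is called {\sl quiet} if
$$
\int_{\tau_k-l}^{\tau_k+l}K_Z(\tau)\,d\tau\to0\qquad\text{for all }l\text{ and }Z,
$$
and {\sl very quiet} if these integrals are $o(1/\tau_k)$.

Under \eqref{loc}, every sequence $\tau_k\to\infty$ is quiet. If only $\Ecal<\infty$, let $Z_i$ be closed discs exhausting $\DD$, and extend $K_{Z_i}$ by zero to $\tau<0$. The function $\sum_i2^{-i}\min\{1,\int_{\tau-i}^{\tau+i}K_{Z_i}\}$ has mean zero at infinity, so it tends to zero outside a set of density zero. Every sequence $\tau_k\to\infty$ avoiding this set is quiet.

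Given a quiet sequence, we write $e_k(\tau,z)=e(\tau_k+\tau,z)$, and similarly for the other quantities. By \eqref{pointwise} and \eqref{energy}, locally on $\RR\times\DD$,
\begin{equation}\label{small}
e_k\text{ is bounded in }L^\infty_\tau L^2_z,\qquad b_k\to0\text{ in }L^2,\qquad \kappa_k,\Pi_k,j_k,P_k,q_k,w_k\to0\text{ in }L^1 .
\end{equation}

\section{Compactness based on the finite speed of propagation}\label{sec-trans}
For $u\in L^2(\RR\times\RR^2;\RR^2)$, let $u=u^{\rm cf}+u^{\rm df}$ be the decomposition in $z$ into curl-free and divergence-free parts.

\begin{proposition}\label{prop-trans}
Let $\tau_k$ be quiet and $\varphi\in C_c^\infty(\RR\times\DD)$. If $u_k:=\varphi e_k$ converges weakly in $L^2(\RR^3)$ to $u_\infty$, then $u_k^{\rm df}\to u_\infty^{\rm df}$ strongly in $L^2(\RR^3)$.
\end{proposition}

Let $f_k=\varphi j_k$. By \eqref{maxwell},
\begin{equation}\label{uk}
\curl u_k=\del_\tau(\varphi\Omega b_k)+r_k,\qquad \del_\tau u_k=\nabla^\perp(\varphi b_k/\Omega)-f_k+r_k',
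\end{equation}
where $r_k,r_k'$ are supported in $\supp\varphi$ and bounded in $L^\infty_\tau L_z^2$. In particular $f_k$ is bounded in $H^{-1}(\RR^3)$, as well as in $L^1(\RR^3)$. Denote by $(\omega,\xi)$ the variables dual to $(\tau,z)$, and let $\Gamma_M=\{|\omega|\ge M(1+|\xi|)\}$.

\begin{lemma}\label{lem-freq}
For large $M$, uniformly in $k$,
$$
\int_{\Gamma_M}\omega^{-2}|\hat f_k|^2\,d\omega d\xi\le CM^{-2}\log M .
$$
\end{lemma}
\begin{proof}
We drop the index $k$. Choose real even functions $\alpha\in C_c^\infty(\RR)$ and $\gamma\in C_c^\infty(\RR^2)$, supported in the unit balls, whose Fourier transforms are nonnegative and at least $1$ on the balls of radius $2$. For $\lambda=2^iM$, $i\ge0$, put
$$
Q_\lambda[\psi]=\iint\lambda\,\alpha(\lambda(\tau-\tau'))\,\psi(\lambda(z-z'))\,f(\tau,z)\cdot f(\tau',z')\,d\tau dz\,d\tau'dz' .
$$
The boxes $\{\lambda\le|\omega|\le2\lambda,\ |\xi|\le2\lambda/M\}$ cover $\Gamma_M$. So by Plancherel's identity,
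$$
\int_{\Gamma_M}\omega^{-2}|\hat f|^2\le\sum_\lambda\lambda^{-2}\int\hat\alpha(\omega/\lambda)\hat\gamma(M\xi/\lambda)|\hat f|^2=CM^{-2}\sum_\lambda Q_\lambda[\gamma(\cdot/M)] .
$$
With a fixed cut-off we write $\gamma(y/M)=\gamma_0(y)+\gamma_1(y)$. Here $\gamma_0$ is supported in $|y|\le3$, with derivatives bounded uniformly in $M$, and $|\gamma_1|\le C\one_{\{2\le|y|\le M\}}$.

The first part is controlled by the $H^{-1}$ norm:
$$
\sum_\lambda|Q_\lambda[\gamma_0]|\le C\int\sum_\lambda\lambda^{-2}\big(1+|(\omega,\xi)|/\lambda\big)^{-3}|\hat f|^2\le C\|f\|_{H^{-1}}^2\le C .
$$
For the second part we use $|f|\le Cn_0\one_{\supp\varphi}$. Since $|\tau-\tau'|\le1/\lambda\le 1/M$, the bound \eqref{speed} moves the inner integral from the time $\tau'$ to the time $\tau$:
$$
|Q_\lambda[\gamma_1]|\le C\int|f(\tau,z)|\int_{\DD\cap\{1/\lambda\le|z'-z|\le2M/\lambda\}}n_0(\tau,z')\,dz'\,d\tau dz .
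$$
Each $z'$ lies in at most $C\log M$ of these annuli. By \eqref{energy}, $\sum_\lambda|Q_\lambda[\gamma_1]|\le C\log M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-trans}]
The second equation in \eqref{uk} and Lemma \ref{lem-freq} give $\int_{\Gamma_M}|\hat u_k|^2\le CM^{-2}\log M$. Outside $\Gamma_M$ and for $|\xi|\ge M$, the first equation gives
$$
|\widehat{u_k^{\rm df}}|\le2M|\widehat{\varphi\Omega b_k}|+M^{-1}|\hat r_k| .
$$
The $L^2$ norm of the right-hand side is at most $o(1)+C/M$ as $k\to\infty$. The remaining frequencies form a bounded set. There $\hat u_k\to\hat u_\infty$ pointwise and boundedly, because the $u_k$ have a common compact support. We let $k\to\infty$ and then $M\to\infty$.
\end{proof}

\section{Technical lemmas on Cauchy transforms}\label{sec-cauchy}
For a compactly supported function or measure $\sigma$ on $\RR^2=\mathbb C$, we write
$$
\Ccal\sigma(z)=\frac1{2\pi}\int\frac{\sigma(y)\,dy}{z-y},\qquad\text{so that }\ 2\bar\del\,\Ccal\sigma=\sigma .
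$$
If $u$ is a compactly supported $L^2$ vector field, then $\mathbf u^{\rm cf}=\Ccal(\dv u)$. The first lemma is a variant of the argument in \cite{Del}, \cite{Sch}.

\begin{lemma}\label{lem-delort}
Let $\sigma_k$ be real measures supported in $Z$, with $\Ccal\sigma_k\in L^2_{\rm loc}$ and $\sigma_k\rightharpoonup0$. Suppose that $|\sigma_k|\le\mu_k$, where $\mu_k\rightharpoonup\mu$ as Radon measures on $\DD$. Then for $\psi\in C_c^\infty(\RR^2)$,
$$
\limsup_{k\to\infty}\Big|\int\psi\,(\Ccal\sigma_k)^2dz\Big|\le\sum_{y\in Z}|\psi(y)|\,\mu(\{y\})^2 .
$$
\end{lemma}
\begin{proof}
Let $\Psi=\Ccal\psi$. For smooth $\sigma$, partial fractions give
$$
\int\psi\,(\Ccal\sigma)^2dz=-\frac1{2\pi}\iint\frac{\Psi(y)-\Psi(y')}{y-y'}\,d\sigma(y)d\sigma(y').
$$
The kernel is bounded, and it is continuous off the diagonal. The measure $\sigma_k$ belongs to $H^{-1}$, so it has no atom. Hence the formula extends to $\sigma_k$ by mollification. By Taylor's formula,
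$$
\Big|\frac{\Psi(y)-\Psi(y')}{y-y'}-\del_z\Psi(y)\Big|\le\tfrac12|\psi(y)|+C_\psi|y-y'| .
$$
Continuous kernels contribute nothing in the limit, since $\sigma_k\otimes\sigma_k\rightharpoonup0$. So we may subtract $\del_z\Psi(y)$ and cut the kernel off to $|y-y'|\le\delta$. The upper limit is then at most the integral of $|\psi(y)|+C_\psi\delta$ over $Z^2\cap\{|y-y'|\le\delta\}$ with respect to $\mu\otimes\mu$. Let $\delta\to0$.
\end{proof}

The next lemma provides the direction of our multiplier. It is essential that its constant does not depend on how concentrated the density $\nu$ is.

\begin{lemma}\label{lem-direction}
Let $\sigma,\nu$ be real, bounded and compactly supported, with $|\sigma|\le\nu$ and $\int\nu>0$. For $\eta>0$ put
$$
U=\Ccal\sigma,\qquad G=\Ccal\nu,\qquad I=\frac1{2\pi}\int\frac{\nu(y)\,dy}{|z-y|},\qquad \beta=\frac{\bar U^2+\eta^2\bar G^2}{|U|^2+\eta^2I^2}.
$$
Then $|\beta|\le1$ and, with a universal constant $C$,
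$$
\int_{\RR^2}\big(|U|^2-\re(U^2\beta)\big)dz\le C\eta\Big(\int\nu\Big)^2 .
$$
\end{lemma}
\begin{proof}
Clearly $|U|,|G|\le I$, so $|\beta|\le1$. Define
$$
\Theta(z)=\frac1{4\pi^2}\iint\Big|\frac{z-y}{|z-y|}-\frac{z-y'}{|z-y'|}\Big|\,\frac{\nu(y)\nu(y')}{|z-y||z-y'|}\,dydy' .
$$
For $y\ne y'$ the kernel is locally integrable in $z$, and it is $O(|z|^{-3})$ at infinity. By translation, rotation and scaling, its integral does not depend on $y,y'$. Thus $\int\Theta=C(\int\nu)^2$.

For complex numbers $\omega,\omega'$ of modulus one, both $1-\re(\omega\bar\omega')$ and $|\im(\omega\bar\omega')|$ are at most $|\omega-\omega'|$. Since $\sigma$ is real, this gives $I^2-|G|^2\le\Theta$ and $|\im(U\bar G)|\le\Theta$. Therefore
$$
|U|^2-\re(U^2\beta)=\eta^2\,\frac{|U|^2(I^2-|G|^2)+2\big(\im(U\bar G)\big)^2}{|U|^2+\eta^2I^2}\le\frac{3\eta^2|U|I\,\Theta}{|U|^2+\eta^2I^2}\le\frac32\eta\,\Theta .
$$
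Integration in $z$ completes the proof.
\end{proof}

The last lemma will control the time derivative of the multiplier. For $0<h<1/2$ and $i=1,2$, let $\Ical_i$ denote convolution with $(h+|z|)^{-i}$.

\begin{lemma}\label{lem-max}
Let $m$ and $W\ge0$ be bounded functions vanishing outside $\DD$, with $m\ge1$ on $\DD$. Then, with a universal constant $C$,
$$
\int_\DD\frac{\Ical_1W\;\Ical_2W}{\Ical_1m}\,dz\le C\log(1/h)\int_\DD\frac{W^2}m\,dz .
$$
\end{lemma}
\begin{proof}
Let $v=W/m$, and let $\mathcal Mv(y)=\sup_{r>0}\int_{B(y,r)}vm\big/\int_{B(y,r)}m$ for $y\in\DD$. By the Besicovitch covering theorem, $\mathcal M$ is bounded on $L^2(m\,dy)$ with a norm independent of $m$, see \cite[Theorem 2.19]{Mat}.

Fix $y\in\DD$ and $r\ge h$. Then
$$
\inf_{B(y,r)}\Ical_1m\ge\frac12\int\frac{m(y')\,dy'}{r+|y-y'|},\qquad r^{-2}\int_{B(y,r)}\Ical_1W\,dz\le C\int\frac{v(y')m(y')\,dy'}{r+|y-y'|}.
$$
The kernel $(r+|y-y'|)^{-1}$ is a positive superposition of indicator functions of balls centered at $y$. Hence
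$$
r^{-2}\int_{B(y,r)}\frac{\Ical_1W}{\Ical_1m}\,dz\le C\mathcal Mv(y).
$$
For $y,z\in\DD$ we have $(h+|z-y|)^{-2}\le C\sum_rr^{-2}\one_{B(y,r)}(z)$, where the sum runs over the $O(\log(1/h))$ radii $r=2^ih\le4$. So the integral in the statement is at most $C\log(1/h)\int v\,\mathcal Mv\,m\,dy$. We conclude by the Cauchy-Schwarz inequality.
\end{proof}

\section{Vanishing of the rescaled field}\label{sec-weak}
\begin{proposition}\label{prop-weak}
Let $\tau_k$ be quiet. Then $e_k\to0$ in $L^2_\tau L^p_z$ locally on $\RR\times\DD$, for every $1\le p<2$. Moreover $(\varphi e_k)^{\rm df}\to0$ in $L^2(\RR^3)$ for every $\varphi\in C_c^\infty(\RR\times\DD)$.
\end{proposition}
Subsequences of quiet sequences are quiet, so we may pass to subsequences freely.

\subsection{The Hopf differential}
We claim that
\begin{equation}\label{Hzero}
H_k\to0\quad\text{in }\mathcal D'(\RR\times\DD).
\end{equation}
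By \eqref{momentum} and \eqref{small}, $\dv\Sigma_k\to0$ in distributions. By \eqref{hopf} this means $\bar\del H_k\to0$. Let $\alpha\in C_c^\infty(\RR)$. The functions $\int\alpha H_k\,d\tau$ are bounded in $L^1_{\rm loc}(\DD)$, and any weak limit $H_*$ of them is holomorphic. By \eqref{weight}, \eqref{energy} and \eqref{small}, applied on an exhaustion of $\DD$,
$$
\int_\DD\Omega|H_*|\,dz\le8\Ecal\|\alpha\|_{L^1}.
$$
The circular means of $|H_*|$ are nondecreasing in the radius, while $\int_\DD\Omega\,dz=\infty$. So $H_*=0$, which proves \eqref{Hzero}.

\subsection{Conclusion of this section}
Fix $\varphi$ supported in $\RR\times Z$, and put $u_k=\varphi e_k$ and $\sigma_k=\dv u_k=\varphi\rho_k+\nabla\varphi\cdot e_k$. Then $|\sigma_k|\le C(1+n_k)$. By \eqref{uk}, $\del_\tau\sigma_k=\dv(r_k'-f_k)$, with $r_k'-f_k$ bounded in $L^\infty_\tau L^1_z$. Along a subsequence, $u_k\rightharpoonup u_\infty$ in $L^2$ and, by the Arzel\`a-Ascoli theorem, $\sigma_k(\tau)\rightharpoonup\sigma_\infty(\tau)$ as measures for every $\tau$. Note that $\Ccal\sigma_k(\tau)$ is bounded in $L^2$, so $\Ccal\sigma_\infty(\tau)\in L^2$.

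By \eqref{mass} and \eqref{small} we may also assume that $n_k(\tau)\rightharpoonup\mu$ for every $\tau$, where $\mu$ is a Radon measure on $\DD$ independent of $\tau$. Then $|\sigma_k-\sigma_\infty|\le C(1+n_k+\mu)$.

Proposition \ref{prop-trans} shows that $\mathbf u_k-\mathbf u_\infty-\Ccal(\sigma_k-\sigma_\infty)\to0$ in $L^2(\RR^3)$. On the other hand, \eqref{Hzero} gives $(\mathbf u_k-\mathbf u_\infty)^2\to-\mathbf u_\infty^2$ in distributions. We apply Lemma \ref{lem-delort} to $\sigma_k-\sigma_\infty$ at each $\tau$ and use Fatou's lemma. For all $\psi\in C_c^\infty(\RR^3)$ this yields
$$
\Big|\int\psi\,\mathbf u_\infty^2\,d\tau dz\Big|\le C\int\sum_{y\in Z}|\psi(\tau,y)|\,\mu(\{y\})^2\,d\tau,
$$
with $C$ independent of $\psi$. So the $L^1$ function $\mathbf u_\infty^2$ is dominated by a measure carried by countably many lines. Hence $u_\infty=0$, and $u_k^{\rm df}\to0$ in $L^2$.

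It also follows that $\sigma_\infty=0$. The operator $\Ccal$ is compact from measures on $Z$ to $L^p(\DD)$ for $p<2$. So $\Ccal\sigma_k(\tau)\to0$ in $L^p(\DD)$ for each $\tau$, with a uniform bound. Dominated convergence completes the proof of Proposition \ref{prop-weak}. \qed

\section{Decay of the electric energy}\label{sec-strong}
\begin{proposition}\label{prop-strong}
Let $\tau_k$ be very quiet. Then $e_k\to0$ in $L^2_{\rm loc}(\RR\times\DD)$.
\end{proposition}

\subsection{Preparation}
Fix $0\le\alpha\in C_c^\infty((-l,l))$, a compact set $Z_0\subset\DD$ and $\delta,\eta>0$. Choose $\chi\in C_c^\infty(\DD)$ with
$$
0\le\chi\le1,\qquad \chi=1\text{ on }Z_0,\qquad |\nabla\chi|\le\delta\Omega .
$$
This is possible because the metric $\Omega^2|dz|^2$ is complete. Then choose $\zeta\in C_c^\infty(\DD)$ with $0\le\zeta\le1$ and $\zeta=1$ near $\supp\chi$, and let $Z=\supp\zeta$. Constants $C$ may depend on these cut-offs, but not on $k$ or $\eta$. We drop the index $k$ from the translated quantities and put
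$$
h=\exp(-\tau_k),\qquad \epsilon=\int_{-l-2}^{l+2}K_Z\,d\tau .
$$
Thus $s\simeq h^{-1}$ on the time interval considered, and $\epsilon\log(1/h)\to0$.

Let $\tilde f$ be the convolution of $f$ in $\tau$ with $h^{-1}\theta(\tau/h)^2$, where $\theta\in C_c^\infty((-1,1))$ is real and $\int\theta^2=1$. Let $S$ be a nonnegative radial mollifier in $z$ at scale $h$, with kernel supported in $|z|\le h$. We define
$$
m=\zeta^2\tilde n+\one_\DD,\qquad \kappa^*(\tau)=\one_Z\,h^{-1}\!\int_{\tau-h}^{\tau+h}\kappa\,d\tau',\qquad W=\sqrt{m\kappa^*}.
$$
By \eqref{energy}, \eqref{pointwise} and the Cauchy-Schwarz inequality,
\begin{gather}
\int m\,dz\le C,\qquad \int_{-l}^l\!\int\kappa^*\,dzd\tau\le C\epsilon,\qquad \int_{-l}^l\!\int W\,dzd\tau\le C\epsilon^{1/2},\label{W1}\\
\zeta\big(|\tilde j|+|\tilde q|+|\tilde P|+\tilde\kappa+h^{-1}|\tilde w|+|\del_\tau\tilde w|\big)\le CW .\label{W2}
\end{gather}
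For the last term in \eqref{W2} we used $|(\theta^2)'|\le C|\theta|$ and $|w|\le Ch\sqrt{n\kappa}$.

At each time we apply Lemma \ref{lem-direction} with
$$
\sigma=S(\zeta^2\tilde\rho),\qquad \nu=Sm .
$$
This defines $U,G,I$ and $\beta$, which are smooth in $\tau$. Our multiplier is
$$
Y=\alpha\chi\,\Xi,\qquad \Xi:=2S\Ccal(\one_\DD\beta),\qquad\text{so that }\ \bar\del\Xi=S(\one_\DD\beta).
$$

\subsection{Comparison of $U$ with the electric field}
\begin{lemma}\label{lem-compare}
As $k\to\infty$,
$$
\int\alpha\chi|\mathbf e-U|^2\,d\tau dz\to0,\qquad \int\alpha\,|S(\chi\tilde H)-\chi U^2|\,d\tau dz\to0 .
$$
\end{lemma}
\begin{proof}
Let $V=\Ccal(\zeta^2\rho)$, so that $U=S\tilde V$. The difference $\zeta^2\mathbf e-V$ is the sum of $\Ccal(\nabla\zeta^2\cdot e)$ and the complex form of $(\zeta^2e)^{\rm df}$. Both tend to zero in $L^2([-l-1,l+1]\times\DD)$ by Proposition \ref{prop-weak}. For the first one we take $p=4/3$ and use Young's inequality, as $1/z\in L^{4/3}_{\rm loc}$.

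We next show that translations of size at most $h$ change $V$ by $o(1)$ in $L^2([-l,l]\times\DD)$. By H\"older's inequality and \eqref{L4},
$$
\|\zeta^2\rho\|_{L^{4/3}_z}\le Ch^{-1}\|\zeta\phi\|_{L^4_z}\le Ch^{-1/2}(K_Z+h^2)^{1/4}.
$$
Since $\|(z+d)^{-1}-z^{-1}\|_{L^{4/3}(\RR^2)}=C|d|^{1/2}$, Young's inequality gives
$$
\|V(\tau,\cdot+d)-V(\tau,\cdot)\|_{L^2(\RR^2)}\le C(K_Z(\tau)+h^2)^{1/4},\qquad |d|\le h .
$$
This settles the translations in $z$, and it allows us to replace $V$ by $SV$. By \eqref{mass},
$$
\|\del_\tau SV\|_{L^2(\DD)}\le Ch^{-1}\|j\|_{L^1(Z)}\le Ch^{-1}K_Z^{1/2},
$$
which settles the translations in $\tau$.

Consequently $U-V\to0$ in $L^2([-l,l]\times\DD)$, and the first limit follows. Moreover, translations of size at most $h$ change $\chi H=\chi(\zeta^2\mathbf e)^2$ by $o(1)$ in $L^1([-l,l]\times\RR^2)$. So $S(\chi\tilde H)-\chi H\to0$ in this space. Together with the first limit, this gives the second.
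\end{proof}

\subsection{Bounds on the multiplier}
The derivatives of order $i\le2$ of $S(z^{-1})$ and of $S(|z|^{-1})$ are bounded by $C(h+|z|)^{-1-i}$. Since $|\beta|\le1$, we get
\begin{equation}\label{Xi1}
|\Xi|\le C_0,\qquad |\nabla\Xi|\le C\log(1/h),\qquad |\nabla^2\Xi|\le Ch^{-1},
\end{equation}
with $C_0$ universal. For the time derivative, \eqref{mass} gives
$$
\del_\tau(\zeta^2\tilde\rho)=-\dv(\zeta^2\tilde j)+2\zeta\nabla\zeta\cdot\tilde j,\qquad \del_\tau m=-\dv(\zeta^2\tilde q)+2\zeta\nabla\zeta\cdot\tilde q-\zeta^2\tilde\kappa .
$$
By \eqref{W2}, it follows that $|\del_\tau U|+|\del_\tau G|+|\del_\tau I|\le C\Ical_2W$ on $\DD$. We also have $2\pi I\ge\Ical_1m$. Now $\beta$ is a smooth function of $(U,G,I)$, homogeneous of degree zero, on the set $\{|U|,|G|\le I,\ I>0\}$. Hence
$$
|\del_\tau\beta|\le C_\eta\frac{\Ical_2W}{\Ical_1m}\ \text{ on }\DD,\qquad |\del_\tau\Xi|\le C\,\Ical_1(\one_\DD|\del_\tau\beta|).
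$$
The operator $\Ical_1$ is symmetric. So Lemma \ref{lem-max} and \eqref{W1} give
\begin{equation}\label{Xi2}
\int_{-l}^l\!\int W|\del_\tau\Xi|\,dzd\tau\le C_\eta\int_{-l}^l\!\int_\DD\frac{\Ical_1W\;\Ical_2W}{\Ical_1m}\,dzd\tau\le C_\eta\,\epsilon\log(1/h).
\end{equation}

\subsection{Conclusion of this section}
The coefficients of \eqref{momentum} do not depend on $\tau$. We mollify this identity in $\tau$ and integrate it against $Y$:
$$
\aligned
\int\tilde\Sigma:\nabla Y={}&\int(\tilde P+\Omega^2\del_\tau\tilde w)\cdot(Y-\del_\tau Y)-\int\tilde\Pi:\nabla Y\\
&-\int\tilde\kappa\,Y\cdot\nabla\log\Omega-\int\tilde w\cdot\nabla\big(\Omega^{-2}\dv(\Omega^2Y)\big).
\endaligned
$$
We have $\zeta=1$ on the support of $Y$. By \eqref{W1}--\eqref{Xi2}, the right-hand side is bounded by $C\epsilon^{1/2}+C_\eta\epsilon\log(1/h)$, which tends to zero. By \eqref{hopf}, the left-hand side equals
$$
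-\re\int\alpha\,S(\chi\tilde H)\,\one_\DD\beta-\re\int\alpha\,\tilde H\,\Xi\,\bar\del\chi .
$$
By \eqref{weight} and the choice of $\chi$, the second integral is bounded by $8C_0\delta\Ecal\|\alpha\|_{L^1}+o(1)$. Lemma \ref{lem-compare} then gives
$$
\limsup_{k\to\infty}\ \re\int\alpha\chi\,U^2\beta\le8C_0\delta\Ecal\|\alpha\|_{L^1}.
$$
The integrand in Lemma \ref{lem-direction} is nonnegative, and $\int\nu\le C$. Using that lemma and Lemma \ref{lem-compare} once more,
$$
\limsup_{k\to\infty}\int\!\!\int_{Z_0}\alpha|e|^2\,dzd\tau\le8C_0\delta\Ecal\|\alpha\|_{L^1}+C\eta .
$$
We let $\eta\to0$ and then $\delta\to0$. Proposition \ref{prop-strong} is proved. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec-conclusion}
By Subsection \ref{subsec-quiet}, it suffices to prove (a) and (b) along every sequence $T=T_k$ such that $\tau_k=\log T_k$ is quiet. This covers both the localized case and the finite energy case. Put
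$$
F_T(t,x)=TF(Tt,Tx),\qquad J_T(t,x)=T^2J(Tt,Tx).
$$
Then $\|F_T(t)\|_{L^2}^2\le2\Ecal$ and $\|J^\nu_T(t)\|_{L^1}\le\Ecal$. Compact subsets of $\{r<t\}$ correspond to compact subsets of $\RR\times\DD$, and on them
\begin{equation}\label{FT}
|F_T|\simeq|e_k|+|b_k| .
\end{equation}

\subsection{Proof of (a) and (b)}
By Proposition \ref{prop-weak}, $F_T\to0$ in $L^p_{\rm loc}(\{r<t\})$ for $p<2$. By \eqref{flux}, $F_T\to0$ in $L^2_{\rm loc}(\{r>t>0\})$. The cone $r=t$ has measure zero, so the $L^2$ bound and H\"older's inequality give $F_T\to0$ in $L^p_{\rm loc}(\{t>0\})$. This proves the first limit in (b).

Next, $J_T^\nu=\del_\mu F_T^{\mu\nu}\to0$ in distributions on $\{t>0\}$. Let $\chi\in C_c^\infty(\RR^2)$. Since $\del_\nu J_T^\nu=0$, the functions $t\mapsto\int J_T^0(t,x)\chi(x)\,dx$ are uniformly bounded and uniformly Lipschitz. Hence they tend to zero at $t=1$, which is (a) for such $\chi$. The general case follows by uniform approximation on $\{|x|\le2\}$, because $\int_{|x|\ge2}|J_T^0(1,x)|\,dx\to0$ by \eqref{flux}.

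For the second limit in (b), fix a small $\delta>0$. The contribution of $\{r\le(1-\delta)t\}$ tends to zero by \eqref{L4}. For the rest we apply $\|f\|_4^4\le C\|f\|_2^2\|\nabla_xf\|_2^2$ to $|\phi|$ multiplied by a cut-off in $x/t$. For large $t$ this gives
$$
\int_{r\ge(1-\delta)t}|\phi|^4dx\le C\int_{r\ge(1-2\delta)t}|\phi|^2dx,
$$
with $C$ independent of $\delta$. We have $|\phi|^2\le2\Tcal(\del_t,L)$. So by the two bounds in \eqref{flux}, the average of the right-hand side over $[T,2T]$ is at most $C\delta+o(1)$. Let $\delta\to0$.

\subsection{Proof of (c)}
Assume \eqref{loc}. For $\tau\ge1$ put
$$
A_c(\tau)=\int_{\exp\tau}^{\exp(\tau+1)}\!\!\int_{r\le ct}|F|^2dx\,\frac{dt}t\le2\Ecal,\qquad B(\tau)=\tau\int_1^\infty\exp(-|\tau-\tau'|)K(\tau')\,d\tau' .
$$
If $\tau_k\to\infty$ and $B(\tau_k)\to0$, then $\tau_k$ is very quiet. In that case $A_c(\tau_k)\to0$ by Proposition \ref{prop-strong} and \eqref{FT}. Consequently, for each $\delta>0$ there is $\delta'>0$ such that $A_c(\tau)\ge\delta$ implies $B(\tau)\ge\delta'$ for large $\tau$. By Proposition \ref{prop-mor}, $\int_1^\infty B(\tau)\,d\tau/\tau<\infty$. Therefore
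$$
\int_{\{A_c\ge\delta\}}\frac{d\tau}\tau<\infty\qquad\text{for every }\delta>0 .
$$
In particular each set $\{A_c\ge\delta\}$ has density zero. So $\tau^{-1}\int_1^\tau A_c\to0$, and this is (c). \qed

\section{Scattering profiles: proof of Theorem \ref{thm2}}\label{sec-profile}
Consider the Hermitian form $Q(\Phi)=\im(\bar\Phi_1\Phi_2)$ on $\mathbb C^2$. It satisfies $|Q(\Phi)-Q(\Phi')|\le\frac12|\Phi-\Phi'||\Phi+\Phi'|$. Its value on $(\phi,D_t\phi)$ is $-J^0$. On the comparison function in \eqref{da} the cross terms cancel, and its value is
$$
t^{-2}\sqrt{1-|y|^2}\,\big(|a_+(y)|^2-|a_-(y)|^2\big),\qquad y=x/t,
$$
whatever the phases are. Also $\|(\phi,D_t\phi)\|_{L^2}\le\sqrt{2\Ecal}$. We integrate against $\chi(x/t)$ with $\chi$ continuous and $|\chi|\le1$, apply Theorem \ref{thm1}(a), and take the supremum over $\chi$. This gives
\begin{equation}\label{gap}
\int_\DD\sqrt{1-|y|^2}\,\big||a_+|^2-|a_-|^2\big|\,dy\le d\,\big(\sqrt{2\Ecal}+d/2\big).
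\end{equation}
Here $d=\limsup_{t\to\infty}d_a(t)$ for a general finite energy solution. Under \eqref{loc} one may take $d=\liminf_{t\to\infty}d_a(t)$.

The necessity in (a) is the case $d=0$. Conversely, let $|a_+|=|a_-|$, and define $f\in H^1$ by $\gamma^3\hat f(-\gamma y)=|a_+(y)|$. Let $f_i$ be the part of $f$ with frequencies $i\le|\xi|<i+1$. The functions $f_i$ and $\langle\nabla\rangle f_i$ are smooth, and all their derivatives vanish at infinity. So if $|x_i|\to\infty$ fast enough, then $f_+=\sum_if_i(\cdot-x_i)$ and $\langle\nabla\rangle f_+$ are smooth, and $|\hat f_+|=|\hat f|$. The free solution $\phi=2\re(e^{it\langle\nabla\rangle}f_+)$ is smooth and real, so it solves \eqref{MKG} with $A=0$. By \eqref{free}, $a$ is a profile of it.

For (b), let $a$ be the profile \eqref{free} of $\psi$, so that $a_\pm(y)=\frac12\gamma^3|\hat\phi_0(\mp\gamma y)|$. Since $|\hat\phi_0|$ is not even, the left-hand side of \eqref{gap} for this pair is a number $c_1>0$. The given data satisfy the Gauss constraint and \eqref{loc}, with $2\Ecal=\vep^2\|\phi_0\|_{H^1}^2$. We apply \eqref{gap} to the pair $\vep a$ and obtain
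$$
c_1\vep^2\le d\,\big(\vep\|\phi_0\|_{H^1}+d/2\big),\qquad d=\liminf_{t\to\infty}d_{\vep a}(t).
$$
Thus $d\ge c_0\vep$, with $c_0>0$ depending only on $\phi_0$. By the triangle inequality, the lower limit in (b) is at least $d$. \qed

\appendix
\section{Proof of Lemma \ref{lem-id}}
In the coordinates $(s,z)$ the volume density is $R^2$, and
$$
F^{as}=R^{-2}e_a,\qquad F^{12}=R^{-3}b,\qquad R^2J^s=\rho,\qquad R^2J^a=s^{-1}j_a .
$$
The equations $\del_\mu(R^2F^{\mu\nu})=R^2J^\nu$ are then the first and third identities in \eqref{maxwell}. The relation $dF=0$ reads $\del_s(s\Omega b)=\curl e$, which is the second. The first identity in \eqref{mass} follows.

The Klein-Gordon equation gives $\Box|\phi|^2=2(\overline{D^\alpha\phi}D_\alpha\phi+|\phi|^2)$. So the matrix $\mathsf S_{ab}=\Tcal(\del_a,\del_b)$ is
\begin{equation}\label{stress}
\mathsf S=\Sigma+\Pi+\mathcal L\,\mathrm{Id},\qquad \mathcal L:=-\tfrac14R^2\Box|\phi|^2=\tfrac14\Omega^2(\del_\tau+1)\del_\tau|\phi|^2-\dv w,
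\end{equation}
and $\tr\mathsf S=\kappa+2\mathcal L$. The Lie derivatives of $g$ along $\del_s$ and $\del_a$ are $2s^{-1}R^2|dz|^2$ and $2(\del_a\log\Omega)R^2|dz|^2$. Contracting the conservation law for $\Tcal$ with these two vector fields, we find
$$
\del_\tau\big(R^2\Tcal(\del_s,\del_s)\big)+\dv(\Omega^{-2}P)=-\tr\mathsf S,\qquad (\del_\tau+1)P+\dv\mathsf S=(\tr\mathsf S)\nabla\log\Omega .
$$
Since $n=R^2\Tcal(\del_s,\del_s)+\frac12\Omega^2(\del_\tau+1)|\phi|^2$, the first equation is the second identity in \eqref{mass}. The second equation becomes \eqref{momentum} once we insert
$$
\nabla\mathcal L-2\mathcal L\nabla\log\Omega=\Omega^2\nabla(\Omega^{-2}\mathcal L)=\Omega^2(\del_\tau+1)\del_\tau w-\Omega^2\nabla(\Omega^{-2}\dv w).
$$

\end{document}
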